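\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{prf}{\noindent{\it Proof.}\ }{\hfill$\Box$\medskip}
\newenvironment{prfn}[1]{\noindent{\it Proof of #1.}\ }{\hfill$\Box$\medskip}

\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\ol}{\overline}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}
\title{Ekedahl--Oort types of smooth curves\\ in large characteristic}
\author{Claude}
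\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For fixed $g$ and all sufficiently large primes $p$, we prove that every Ekedahl--Oort stratum of codimension less than $3g-3$ contains the Jacobian of a smooth curve of genus $g$. The analogous statement holds for every Hodge generic family of curves.
\end{abstract}

\section{Introduction}

Recall that a principally polarized abelian variety of dimension $g$ over an algebraically closed field of characteristic $p$ has one of $2^g$ possible $p$-torsion group schemes. These \emph{Ekedahl--Oort types} are indexed by the sequences
\begin{equation}
\nu=(\nu_1,\dots,\nu_g),\qquad \nu_i-\nu_{i-1}\in\{0,1\},\qquad \nu_0:=0.
\end{equation}
The type $\nu$ has $p$-rank $\max\{i:\nu_i=i\}$ and $a$-number $g-\nu_g$. Let $S_\nu\subset\A_g\otimes\Fb$ be the locus of type $\nu$ in the moduli stack, and put
\begin{equation}
c(\nu):=\sum_{i=1}^g(i-\nu_i).
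\end{equation}

\noindent\textbf{Oort's Theorem (\cite{Oort}).}
{\em Each $S_\nu$ is non-empty and locally closed, of pure codimension $c(\nu)$. Its closure $\ol S_\nu$ is a union of strata, and contains $S_\tau$ whenever $\tau_i\le\nu_i$ for all $i$.}

\medskip

Let $g\ge2$. It is a long-standing open question which types occur for Jacobians of smooth curves; see the surveys \cite{P2,P3}. Since $\dim\M_g=3g-3$, the expected dimension of the locus of curves of type $\nu$ is $3g-3-c(\nu)$.

\medskip

\noindent{\bf Problem A.} {\it Does every type of positive expected dimension occur for a smooth curve?}

\medskip

Faber and van der Geer \cite{FG} showed that every $p$-rank occurs, and Glass and Pries \cite{GP} did the same for hyperelliptic curves in odd characteristic. The $p$-rank strata have codimension at most $g$. Individual types were realized by Pries \cite{P1} for $p$-rank at least $g-3$, by Zhou \cite{Zhou} in genus four, and by Li, Mantovan, Pries and Tang \cite{LMPT} under congruence conditions on $p$. Dragutinovi\'c \cite{Dr} bounded the dimensions of many of these loci.

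For small $p$ the answer to Problem A is negative. In characteristic $2$ the $a$-number of a curve is the dimension of the space of sections of a theta characteristic \cite{SV}, so it is at most $(g+1)/2$ by Clifford's theorem. This excludes the type $(1,1,1,1)$, of codimension $6$, in genus four. We show that in each genus only finitely many primes are exceptional.

\begin{thm}\label{main}
For every $g\ge2$ there is a number $p_0(g)$ such that the following holds for all primes $p\ge p_0(g)$.
\begin{itemize}
\item[a)] If $c(\nu)<3g-3$, there is a smooth curve of genus $g$ over $\Fb$ whose Jacobian has type $\nu$. The locus of such curves in $\M_g\otimes\Fb$ has a component of dimension $3g-3-c(\nu)$.
\item[b)] If $c(\nu)=3g-3$, there is a smooth curve of genus $g$ over $\Fb$ whose Jacobian lies in $\ol S_\nu$.
\end{itemize}
\end{thm}

Part a) covers $14$ of the $16$ types in genus four, $27$ of the $32$ in genus five, and $50$ of the $64$ in genus six. We also treat three related problems.

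\medskip

\noindent{\bf Problem B.} {\it Find smooth curves with prescribed $p$-rank and $a$-number.}

\smallskip

\noindent{\bf Problem C.} {\it Find smooth hyperelliptic curves of prescribed type.}

\smallskip

\noindent{\bf Problem D.} {\it Find curves of prescribed type in the reductions of a given family of smooth curves.}

\medskip

All our answers come from one theorem. An irreducible, reduced, locally closed substack $V\subset\M_g\otimes\Qb$ is called \emph{Hodge generic} if its image in $\A_g(\CC)$ lies in no proper special subvariety. This holds if its monodromy group is Zariski dense in $\Sp_{2g}$. After spreading out, $V$ has a reduction $V_p\subset\M_g\otimes\Fb$ at every place of $\Qb$ of large residue characteristic $p$. Throughout, ``for large $p$'' refers to all places whose residue characteristic exceeds a suitable bound.

\begin{thm}\label{general}
Let $V$ be Hodge generic of dimension $n\ge1$. For large $p$ the following holds.
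\begin{itemize}
\item[a)] If $c(\nu)<n$, the locus of type $\nu$ in $V_p$ is non-empty and has a component of dimension $n-c(\nu)$.
\item[b)] If $c(\nu)=n$, the image of $V_p$ in $\A_g\otimes\Fb$ meets $\ol S_\nu$.
\end{itemize}
\end{thm}

The difficulty is that an intersection number computed on a compactification of $V_p$ might come entirely from the boundary. We work on the flag space of Ekedahl and van der Geer \cite{EG}, of dimension $m=n+g(g-1)/2$. There each stratum has two descriptions by Schubert conditions, which correspond to the two parametrizations of Pink, Wedhorn and Ziegler \cite{PWZ}. One description gives an intersection number of order $p^m$. The other gives a \L ojasiewicz inequality near the boundary with an exponent independent of $p$. This inequality implies that an intersection supported on the boundary has degree $O(p^{m-1})$.

The transversality we need comes from the Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite{MPT}. Over $\CC$, theorems of this kind were used to produce intersections by Eterovi\'c and Scanlon \cite{ES} and by Khelifa and Urbanik \cite{KU}. The idea of transferring their consequences to large characteristic appears in work of Urbanik \cite{Ur}. In the direction opposite to ours, Urbanik and Yang \cite{UY} proved that for large $g$ the supersingular Jacobians form a set of dimension at most zero away from a closed locus independent of $p$. Comparing a leading power of $p$ with a boundary term is also the pattern of Hrushovski's twisted Lang--Weil estimate \cite{Hr}.

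\paragraph{Organization of the paper.}
Section \ref{zero} contains the arguments in characteristic zero, and Section \ref{review} recalls the description of types by flags. The boundary inequality is established in Section \ref{boundary} and applied to Problems A--D in Section \ref{solutions}. Section \ref{conclusion} says what remains open. Appendix \ref{app} proves an elementary approximation lemma.

\section{Schubert cells and the Gauss--Manin connection}\label{zero}

Put $N:=g(g-1)/2$ and $r:=g^2$. A \emph{flag} in a symplectic space of dimension $2g$ is a chain of isotropic subspaces $E_1\subset\dots\subset E_g$ with $\dim E_i=i$. We complete it by $E_0:=0$ and $E_{2g-i}:=E_i^\perp$. Flags form a variety $\Fl$ of dimension $r$, and Lagrangian subspaces form a variety $\LG$ of dimension $N+g$. The Schubert cells of a flag $D_\bullet$ are
\begin{equation}
\Omega_\nu(D_\bullet):=\{L\in\LG:\ \dim(L\cap D_i)=i-\nu_i,\ 1\le i\le g\},
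\end{equation}
and $\Omega_\nu(D_\bullet)$ has codimension $c(\nu)$. For $L\in\LG$, the distinct non-zero spaces $L\cap D_j$, $j\le2g$, form a flag, which we denote by $L\cap D_\bullet$.

The group $G:=\Sp_{2g}$ has finitely many orbits on $\Fl\times\Fl$. Among them are
\begin{align}
O'_\nu&:=\{(E_\bullet,D_\bullet):\ E_g\in\Omega_\nu(D_\bullet),\ E_\bullet=E_g\cap D_\bullet\},\\
O''_\nu&:=\{(E_\bullet,D_\bullet):\ D_g\in\Omega_\nu(E_\bullet),\ D_\bullet=D_g\cap E_\bullet\}.
\end{align}
Both have codimension $N+c(\nu)$. In the Weyl group, these two families of orbits correspond to the shortest representatives of the cosets of the symmetric group, taken on one side or on the other.

Now let $V$ be as in Theorem \ref{general}. Choose a smooth connected projective variety $\ol X$ over $\Qb$ and a stable curve $\varpi:\mathcal C\to\ol X$ whose moduli map is generically finite onto the closure of $V$ in $\ol\M_g$. We may assume that the singular fibres lie over a normal crossings divisor. Let $X\subset\ol X$ be a dense affine open set which maps to $V$ by an \'etale morphism, and let $B$ be the reduced divisor $\ol X\setminus X$. Pull-backs of bundles and divisors will often be denoted by the same letters.

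Consider the logarithmic de Rham bundle and the Hodge bundle
\begin{equation}
H:=R^1\varpi_*\bigl(\OO_{\mathcal C}\to\omega_{\mathcal C/\ol X}\bigr),\qquad E:=\varpi_*\omega_{\mathcal C/\ol X}.
\end{equation}
By Serre duality, the cup product makes $H$ a symplectic bundle of rank $2g$, with $E$ a Lagrangian subbundle and $H/E=R^1\varpi_*\OO_{\mathcal C}=E^\vee$.

Let $\ol Y\to\ol X$ be the bundle of flags $E_\bullet$ in $H$ with $E_g=E$, and let $Y$ be its part over $X$. Thus $\dim\ol Y=m:=n+N$. Let
\[
\pi:P\longrightarrow\ol Y
\]
be the bundle of all flags $D_\bullet$ in $H$. Its points are triples $(x,E_\bullet,D_\bullet)$. The orbits $O'_\nu$ and $O''_\nu$ define smooth locally closed subvarieties $Z'_\nu$ and $Z''_\nu$ of $P$. For $j\ge0$, the union of the orbits of codimension at least $N+j$ defines a reduced closed subscheme $Z_j\subset P$. We have
\begin{equation}\label{closures}
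\ol Z{}'_\nu\cup\ol Z{}''_\nu\subset Z_{c(\nu)},\qquad \ol Z{}'_\nu\setminus Z'_\nu\subset Z_{c(\nu)+1},\qquad Z_j=\emptyset\ \ (j>N+g).
\end{equation}

Over $X$, the Gauss--Manin connection defines an algebraic horizontal subbundle $\F\subset TP$, which maps isomorphically onto $\pi^*TY$. Over $\CC$, a local flat trivialization of $H$ gives a holomorphic map
\begin{equation}\label{flat}
(x,E_\bullet,D_\bullet)\longmapsto D_\bullet\in\Fl,
\end{equation}
and $\F$ is the kernel of its differential.

\medskip

\noindent\textbf{Ax--Schanuel Theorem (\cite[Theorem 1.1]{MPT}).}
{\em Let $\mathfrak H_g$ be the Siegel space and $W\subset\mathfrak H_g\times\A_g$ an algebraic subvariety. Let $U$ be a component of the intersection of $W$ with the graph of the uniformization map. If $\dim U>\dim W-\dim\A_g$, then the projection of $U$ to $\A_g$ lies in a proper weakly special subvariety.}

\begin{lem}\label{transversal}
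After shrinking $X$, each $Z'_\nu|_X$ is a finite disjoint union of smooth irreducible locally closed subvarieties $\Sigma$ such that, at every point of $\Sigma$,
\begin{equation}\label{tangent}
\dim(T\Sigma\cap\F)\le\max\bigl(n-c(\nu),0\bigr).
\end{equation}
\end{lem}

\begin{prf}
By noetherian induction, $Z'_\nu|_X$ is a finite disjoint union of smooth irreducible pieces $\Sigma$ on which $e=\dim(T\Sigma\cap\F)$ is constant. It suffices to show that a piece violating \eqref{tangent} does not dominate $X$.

Take a complex point $(x,E_\bullet,D_\bullet)$ of such a piece. The map \eqref{flat} has constant rank on $\Sigma$, so its fibre through this point is a germ of a manifold of dimension $e$. On $Z'_\nu$ the flag $E_\bullet$ is determined by $x$ and $D_\bullet$, so the germ embeds in $X$. The local period map sends it into $\Omega_\nu(D_\bullet)$, with finite fibres by the Torelli theorem.

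Let $V^*$ be the Zariski closure of the image of $X$ in $\A_g$. Then $\bigl(\ol\Omega_\nu(D_\bullet)\cap\mathfrak H_g\bigr)\times V^*$ has pure dimension $\dim\A_g-c(\nu)+n$, and it meets the graph in a component of dimension at least $e>n-c(\nu)$ containing our germ. Hence the image of $x$ lies in a proper weakly special subvariety. This subvariety has positive dimension, because $e>0$. Since $\mathrm{PSp}_{2g}$ is simple, it is contained in a proper special subvariety. There are countably many of these, and none contains $V^*$. So the image of $\Sigma$ contains no non-empty open subset of $X$.
\end{prf}

From now on the affine open set $X$, and hence $B$, is fixed so that Lemma \ref{transversal} holds.

Let $c(\mu)=n$, so that $\ol Z{}''_\mu$ has codimension $m$ in $P$. For $1\le i\le g$ put
\[
\xi_i:=c_1(D_i/D_{i-1})\ \text{ on }P,\qquad \eta_i:=c_1(E_{g+i}/E_{g+i-1})\ \text{ on }\ol Y.
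\]
Since $\pi$ is a tower of projective bundles, in the Chow ring of $P$ we can write
\begin{equation}\label{class}
[\ol Z{}''_\mu]=R_\mu(\xi)+\sum_\alpha\pi^*(a_\alpha)\,R_{\mu,\alpha}(\xi).
\end{equation}
Here $R_\mu$ is a homogeneous polynomial of degree $m$, the $R_{\mu,\alpha}$ are homogeneous of smaller degree, and the $a_\alpha$ are classes of positive codimension on $\ol Y$.

\begin{lem}\label{positive}
The number $\gamma_\mu:=\int_{\ol Y}R_\mu(\eta)$ is positive.
\end{lem}

\begin{prf}
There is a universal polynomial $q$ in Chern classes with the following property. For any bundle $\T$ of rank $g$, evaluate $R_\mu$ on the graded pieces of the tautological flag of $\T$ and push forward from the flag bundle; the result is $q(\T)$. In particular,
\[
\gamma_\mu=\int_{\ol X}q(E^\vee).
\]
Now let $\T$ be the tautological subbundle on $\LG$. Restricting \eqref{class} to a fibre of $\pi$, we see that $R_\mu(\xi)$ is the class of a subvariety of $\Fl$ which maps birationally onto $\ol\Omega_\mu$. Thus $q(\T)=[\ol\Omega_\mu]$.

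Let $\theta$ be the Chern form of $q(E^\vee)$ on $X(\CC)$ for the Hodge metric. The family $\varpi$ has unipotent local monodromy and $E$ is the canonical extension. Hence $\theta$ is integrable and $\gamma_\mu=\int_{X(\CC)}\theta$ (see \cite[\S5]{Ko}, and also \cite{Mu}). We show that $\theta\ge0$ everywhere and $\theta>0$ somewhere. The argument uses a pull--push form, as in \cite{TT}.

Fix $x\in X(\CC)$. The Hodge metric on $H_x$ determines a compact form $G_c$ of $\Sp(H_x)$ and a $G_c$-invariant metric on $\T$. Let $\omega$ be the resulting Chern form of $q(\T)$. The Hodge metric on $E$ is induced by a flat indefinite Hermitian form on $H$, and the metric on $\T$ by a definite one. At $x$ these two forms agree on $E_x$ and are opposite on $E_x$'s orthogonal complement. So at $x$ the curvature of $E$ is the negative of the pull-back of the curvature of $\T$. Passing to $E^\vee$ reverses the sign again. Therefore $\theta_x$ is the pull-back of $\omega$ by the differential of the period map.

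Consider the incidence variety $I:=\{(L,D_\bullet):L\in\Omega_\mu(D_\bullet)\}$, with its projections $\pr_1$ to $\LG$ and $\pr_2$ to $\Fl$. Let $\mathrm{vol}$ be the $G_c$-invariant volume form of mass one on $\Fl$. Then $\pr_{1*}\pr_2^*\mathrm{vol}$ is an invariant form representing $[\ol\Omega_\mu]$. On a compact symmetric space an invariant form is determined by its class, so
\[
\omega=\pr_{1*}\pr_2^*\,\mathrm{vol}.
\]
Locally on $X$, the variety $Z'_\mu$ is the pull-back of $I$ by the period map, and $\dim Z'_\mu=r=\dim\Fl$. Hence $\theta_x$ is obtained by pulling $\mathrm{vol}$ back to $Z'_\mu$ along \eqref{flat} and integrating over the fibre above $x$. The integrand is non-negative, and it is positive wherever $TZ'_\mu\cap\F=0$. By Lemma \ref{transversal}, this equality holds on the open piece of $Z'_\mu$.
\end{prf}

\section{Ekedahl--Oort types and zips: a short review}\label{review}

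Let $p$ be odd. By a \emph{zip} over a scheme of characteristic $p$ we mean a symplectic bundle $H$ of rank $2g$, a Lagrangian subbundle $E$, and an isomorphism
\[
\varphi:(H/E)^{(p)}\longrightarrow D
\]
onto a Lagrangian subbundle $D\subset H$. The superscript denotes pull-back by the absolute Frobenius. These are the symplectic $F$-zips of Moonen and Wedhorn \cite{MW}. A \emph{flag of the zip} is a flag $E_\bullet$ with $E_g=E$. It determines a second flag $\varphi E_\bullet$ by
\begin{equation}\label{conj}
(\varphi E_\bullet)_i:=\varphi\bigl((E_{g+i}/E)^{(p)}\bigr),\qquad 1\le i\le g.
\end{equation}
The \emph{position} of $E_\bullet$ is the $G$-orbit of the pair $(E_\bullet,\varphi E_\bullet)$.

The first de Rham cohomology of a principally polarized abelian scheme is a zip, and over an algebraically closed field zips are classified by the types $\nu$. Fix $(H,E)$ over such a field. The possible maps $\varphi$ form a variety $\Phi$, on which $G$ acts transitively by composition. The locus $\Phi_\nu$ of type $\nu$ has codimension $c(\nu)$. The closure relations among the $\Phi_\nu$ are the same as those among the $S_\nu$, because the morphism from $\A_g\otimes\Fb$ to the stack of zips is smooth and surjective. For these facts see \cite{Oort,MW,EG,Zh}.

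For an orbit $O\subset\Fl\times\Fl$, let $\Phi(O)\subset\Phi$ be the set of zips which have a flag of position $O$. It is a union of loci $\Phi_\nu$. For the two families of orbits introduced above, these sets are the pieces denoted by $G^w$ in \cite{PWZ}.

\medskip

\noindent\textbf{Theorem (\cite[Theorems 1.3, 1.5 and \S11]{PWZ}).}
{\em Each of the two families $\Phi(O'_\mu)$ and $\Phi(O''_\mu)$ lists every isomorphism class of zips exactly once, and the member with index $\mu$ has codimension $c(\mu)$ in $\Phi$.}

\begin{lem}\label{zips}
Over an algebraically closed field the following statements hold.
\begin{itemize}
\item[a)] A zip of type $\nu$ has a flag of position $O'_\nu$.
\item[b)] If a zip of type $\nu$ has a flag whose position has codimension at least $N+j$, then $c(\nu)\ge j$.
\item[c)] For every $\tau$ there is a $\mu$ with $c(\mu)=c(\tau)$ and with the following property: if a zip of type $\nu$ has a flag whose position lies in the closure of $O''_\mu$, then $S_\nu\subset\ol S_\tau$.
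\end{itemize}
\end{lem}

\begin{prf}
Let $F$ be the $p$-linear endomorphism of $H$ induced by $\varphi$. It has kernel $E$ and image $D$. Put $\nu_{2g-i}:=g-i+\nu_i$. A zip of type $\nu$ has a final filtration in the sense of \cite{Oort}, that is, a flag $D_\bullet$ with $F(D_j)=D_{\nu_j}$ for $0\le j\le2g$. Then $\dim(E\cap D_j)=j-\nu_j$. Put $E_\bullet:=E\cap D_\bullet$. Taking orthogonal complements gives $E_{g+\nu_j}=E+D_j$. Hence $\varphi E_\bullet=D_\bullet$, which proves a).

Let $\Fl(E)$ be the variety of flags with $E_g=E$; it has dimension $N$. The map
\[
\Phi\times\Fl(E)\longrightarrow\Fl(E)\times\Fl,\qquad(\varphi,E_\bullet)\longmapsto(E_\bullet,\varphi E_\bullet),
\]
is smooth and surjective, since for fixed $E_\bullet$ it is a projection of homogeneous spaces of $G$ with smooth stabilizers. An orbit $O$ meets $\Fl(E)\times\Fl$ in a subset of codimension $\operatorname{codim}O$. Its preimage therefore has dimension $\dim\Phi+N-\operatorname{codim}O$. So $\Phi(O)$ has codimension at least $\operatorname{codim}O-N$, which gives b).

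For c), the theorem above provides $\mu$ with $\Phi(O''_\mu)=\Phi_\tau$ and $c(\mu)=c(\tau)$. A smooth map is open, so the preimage of the closure of $O''_\mu$ is the closure of the preimage. Its projection to $\Phi$ lies in $\ol\Phi_\tau$.
\end{prf}

\section{An estimate near the boundary}\label{boundary}

We now reduce the objects of Section \ref{zero} at a place of large residue characteristic $p$. We keep the same letters for the reductions, which are defined over $k=\Fb$. Only finitely many varieties, bundles, inclusions of ideals and rational equivalences over $\Qb$ will be used. For large $p$, reduction preserves these data, as well as smoothness, reducedness, irreducibility, ampleness, global generation, intersection numbers and the inequalities \eqref{tangent}. All constants below are independent of $p$ and of the place.

\begin{lem}\label{section}
The zip of the Jacobians over $X$ extends to a zip $(H,E,\varphi)$ over $\ol X$. The section
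\[
s_p:\ol Y\longrightarrow P,\qquad(x,E_\bullet)\longmapsto(x,E_\bullet,\varphi E_\bullet),
\]
satisfies $s_p^*\xi_i=p\,\eta_i$, and over $Y$ it is tangent to $\F$.
\end{lem}

\begin{prf}
The $p$-th power map sends $\OO_{\mathcal C}$ to the kernel of $d:\OO_{\mathcal C}\to\omega_{\mathcal C/\ol X}$, and so induces $\varphi:(R^1\varpi_*\OO_{\mathcal C})^{(p)}\to H$. On a geometric fibre, which is a nodal curve, it identifies $\OO$ with $\ker d$. The edge map from $H^1(\ker d)$ to the first hypercohomology is injective. Thus $\varphi$ is injective on every fibre and its image is a subbundle. This subbundle is Lagrangian because it is so over $X$.

The formula for $s_p^*\xi_i$ follows from \eqref{conj}. Over $X$, the map $\varphi$ is horizontal for the canonical connection on a Frobenius pull-back and the Gauss--Manin connection on $H$ \cite{Ka}. On $Y$, the subbundles $(E_{g+i}/E)^{(p)}$ are horizontal for the canonical connection. Hence $\varphi E_\bullet$ is horizontal.
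\end{prf}

\begin{lem}\label{upper}
For large $p$, the locus of type $\nu$ in $X$ has dimension at most $\max(n-c(\nu),0)$.
\end{lem}

\begin{prf}
By Lemma \ref{zips} a), the locus is covered by the images of the schemes $s_p^{-1}(\Sigma)$, where $\Sigma$ runs over the pieces of $Z'_\nu|_X$. By Lemma \ref{section}, the Zariski tangent spaces of $s_p^{-1}(\Sigma)$ embed in $T\Sigma\cap\F$. Now apply \eqref{tangent}.
\end{prf}

Let $K$ be an algebraic closure of $k((t))$. Let $v$ be its valuation, with $v(t)=1$, and let $\oo$ be its valuation ring. An \emph{arc} of a $k$-variety is an $\oo$-point $y$, and its \emph{centre} is the image of the closed point. For a closed subscheme $W$ with local equations $f_1,\dots,f_l$ at the centre, put
\[
v_W(y):=\min_i v\bigl(f_i(y)\bigr)\in[0,\infty].
\]
Two arcs \emph{agree to order} $\rho>0$ if they coincide modulo the ideal $\{v\ge\rho\}$. In that case they give the same value of $\min(v_W,\rho)$. We call $y$ a \emph{boundary arc} if $0<v_B(y)<\infty$.

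\begin{lem}\label{lift}
Let $\Xi$ be a reduced closed subscheme of a projective space over $k$, of pure dimension and of degree $\kappa$. An arc $a$ with $v_\Xi(a)=\rho>0$ agrees to order $\rho/\kappa$ with an arc of $\Xi$.
\end{lem}

\noindent This is proved in Appendix \ref{app}. The next statement is the main step of the paper.

\begin{thm}\label{estimate}
There is a constant $C$ such that, for large $p$, every boundary arc $y$ of $\ol Y$ satisfies
\begin{equation}
v_{Z_n}\bigl(s_p(y)\bigr)\le C\,v_B(y).
\end{equation}
\end{thm}

\begin{prf}
Call a reduced closed subscheme $W\subset P$ over $\Qb$ \emph{controlled} if there is a constant $C_W$ such that, for large $p$, all boundary arcs satisfy $v_W(s_p(y))\le C_W\,v_B(y)$. Closed subsets of controlled sets are controlled. So are finite unions of controlled sets, since $v_{W_1\cup W_2}\le v_{W_1}+v_{W_2}$. The preimage of $B$ is controlled.

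We show by descending induction that $Z_j$ is controlled for all $j\ge n$. For $j>N+g$ it is empty. Let $j\ge n$, and assume that $Z_{j+1}$ is controlled.

\smallskip

\noindent{\it Step 1: $\ol Z{}'_\nu$ is controlled whenever $c(\nu)\ge j$.}
By noetherian induction over $\Qb$, it suffices to treat an irreducible closed $W\subset\ol Z{}'_\nu$ all of whose proper closed subsets are controlled. We may assume that $W$ lies neither in $Z_{j+1}$ nor over $B$. By \eqref{closures}, a dense open subset of $W$ is then contained in one of the pieces $\Sigma$ of $Z'_\nu|_X$. Let $W_1$ be its complement in $W$. Since $c(\nu)\ge n$, inequality \eqref{tangent} gives
\begin{equation}\label{unramified}
TW\cap\F=0\qquad\text{on }W\setminus W_1.
\end{equation}

Cover $P$ by finitely many affine open sets $U$, each lying over an open subset of $\ol Y$ with \'etale coordinates $u_1,\dots,u_m$ and with an equation $b$ for $B$. Let $\delta_i$ be the lift of $\partial/\partial u_i$ to $\F$, and choose $e\ge0$ so that all $b^e\delta_i$ are regular on $U$. Let $f_1,\dots,f_l$ generate the ideal of $W$ on $U$. By \eqref{unramified}, the $f_\alpha$ and the $m\times m$ minors of the matrix $(b^e\delta_if_\alpha)$ have no common zero outside $W_1$. So the ideal they generate contains the $a$-th power of the ideal of $W_1$, for some $a$ which works for all $U$. These data are chosen over $\Qb$. Put $C_1:=a\,C_{W_1}$.

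Let $p$ be large and let $y$ be a boundary arc. Write $\beta:=v_B(y)$ and $\rho:=v_W(s_p(y))$. We claim that $\rho\le(2C_1+1)\beta$. Suppose not, and choose $U$ containing the centre of $s_p(y)$. As $W_1$ is controlled, one of the generators above has valuation at most $C_1\beta$ at $s_p(y)$. It must be a minor, because $\rho>C_1\beta$.

The functions $\tilde f_\alpha:=f_\alpha\circ s_p$ are regular near the centre of $y$. By Lemma \ref{section},
\[
b^e\,\frac{\partial\tilde f_\alpha}{\partial u_i}=(b^e\delta_if_\alpha)\circ s_p.
\]
After renumbering the $f_\alpha$, the Jacobian $J:=\det(\partial\tilde f_\alpha/\partial u_i)_{1\le\alpha,i\le m}$ therefore satisfies $v(J(y))\le C_1\beta$. Thus
\[
v\bigl(\tilde f_\alpha(y)\bigr)\ge\rho>2\,v\bigl(J(y)\bigr)+\beta.
\]

Apply Newton's lemma \cite[Ch.~III, \S4]{Bou} over a finite extension of $k((t))$ over which $y$ is defined. It gives an arc $y_1$ with
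\[
\tilde f_1(y_1)=\dots=\tilde f_m(y_1)=0
\]
which agrees with $y$ to order $\rho-v(J(y))$. (If $\rho=\infty$, take $y_1=y$.) This order exceeds both $v(J(y))$ and $\beta$. Hence $J(y_1)\ne0$ and $v_B(y_1)=\beta$.

On the other hand, the scheme $\{\tilde f_1=\dots=\tilde f_m=0,\ J\ne0\}$ is \'etale over $k$, so all its $K$-points are defined over $k$. Hence $y_1$ is a constant arc, and $v_B(y_1)$ is $0$ or $\infty$. This contradiction proves the claim, so $W$ is controlled.

\smallskip

\noindent{\it Step 2: $Z_j$ is controlled.}
Let $y=(x,E_\bullet)$ be a boundary arc with $\rho:=v_{Z_j}(s_p(y))>0$. Trivialize $H$ symplectically over $\oo$ so that $E_\bullet$ is the standard flag. Then $Z_j$ corresponds to the union $\Xi\subset\Fl$ of the Schubert varieties of codimension $N+j$. Its degree $\kappa$ in a fixed projective embedding does not depend on $p$.

By Lemma \ref{lift}, the flag $\varphi E_\bullet$ agrees to order $\rho/\kappa$ with an arc of $\Xi$. Since $G\to\Fl$ has Zariski local sections, this arc has the form $h\varphi E_\bullet$, where $h\in G(\oo)$ agrees with $1$ to order $\rho/\kappa$.

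Consider the zip $(H,E,h\varphi)$ over $K$, and let $\nu$ be its type. It need not come from a point of $X$. Lemma \ref{zips} b) gives $c(\nu)\ge j$, and Lemma \ref{zips} a) gives a flag $E'_\bullet$ of this zip of position $O'_\nu$. By properness $E'_\bullet$ extends over $\oo$. Thus $y':=(x,E'_\bullet)$ is a boundary arc with $v_B(y')=v_B(y)$.

The triple $(x,E'_\bullet,h\varphi E'_\bullet)$ is an arc of $\ol Z{}'_\nu$, and it agrees with $s_p(y')$ to order $\rho/\kappa$. By Step 1,
\[
\rho/\kappa\le v_{\ol Z{}'_\nu}\bigl(s_p(y')\bigr)\le C_{\ol Z{}'_\nu}\,v_B(y).
\]
There are finitely many $\nu$, so $Z_j$ is controlled. This completes the induction.
\end{prf}

\section{Solutions to Problems A, B, C, D}\label{solutions}

We first turn the estimate into an existence statement.

\begin{lem}\label{meet}
Let $c(\mu)=n$. For large $p$ there is a point $y\in Y(k)$ with $s_p(y)\in\ol Z{}''_\mu$.
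\end{lem}

\begin{prf}
Put $Z:=\ol Z{}''_\mu$ and $\Gamma:=s_p(\ol Y)$. They have complementary dimensions $r$ and $m$ in $P$. By \eqref{class} and Lemmas \ref{positive} and \ref{section},
\begin{equation}\label{leading}
\Gamma\cdot Z=\gamma_\mu\,p^m+O(p^{m-1}),\qquad\gamma_\mu>0.
\end{equation}
Suppose that the scheme $\Gamma\cap Z$ is supported over $B$. We shall deduce that $\Gamma\cdot Z=O(p^{m-1})$, which contradicts \eqref{leading} for large $p$.

Let $\widetilde Z$ be the normalized blow-up of $Z$ along $\Gamma\cap Z$, with exceptional Cartier divisor $\Delta$. The normal bundle of $\Gamma$ is the restriction of the relative tangent bundle $T_\pi$. The Segre class formula \cite[Proposition 6.1 and \S4.2]{Fu} gives
\begin{equation}\label{segre}
\Gamma\cdot Z=\sum_{i=0}^{r-1}\int_{\widetilde Z}\Delta\,(-\Delta)^i\,c_{r-1-i}(T_\pi).
\end{equation}
We bound $\Delta$ in two ways.

First, let $\Delta_0$ be a component of $\Delta$, of multiplicity $\rho$. Take a $k[[t]]$-point of $\widetilde Z$ transversal to $\Delta_0$ at a general point. Let $z$ be its image in $Z$, and put $y:=\pi(z)$. Then $v_B(y)$ is the multiplicity of $B$ along $\Delta_0$. It is finite, and it is positive by our assumption. So $y$ is a boundary arc. We have $v_\Gamma(z)=\rho$, so $s_p(y)$ agrees with $z$ to order $\rho$. As $z$ is an arc of $Z_n$, Theorem \ref{estimate} gives $\rho\le C\,v_B(y)$. Taking $C$ to be an integer, we conclude that
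\begin{equation}\label{effective}
CB-\Delta\ \text{ is effective on }\widetilde Z.
\end{equation}

Second, put
\[
\V:=\bigotimes_{i=1}^g\wedge^iH,\qquad \ell:=\bigotimes_{i=1}^g\det D_i,\qquad \ell_0:=\bigotimes_{i=1}^g\det(E_{g+i}/E).
\]
The line subbundle $\ell\subset\pi^*\V$ embeds $P$ in the projective bundle of lines in $\V$ over $\ol Y$, and $s_p^*\ell\cong\ell_0^{\otimes p}$. The section $\Gamma$ is the zero scheme of the wedge product
\[
\ell\otimes\pi^*s_p^*\ell\longrightarrow\pi^*{\wedge^2}\V.
\]
Its ideal is therefore a quotient of $\ell\otimes\pi^*(\ell_0^{\otimes p}\otimes\wedge^2\V^\vee)$.

Over $\Qb$, choose an ample divisor $A$ on $\ol Y$ such that $\ell_0(A)$ and $(\wedge^2\V^\vee)(A)$ are globally generated, $A-B$ is ample, and $L:=A-c_1(\ell)$ is ample on $P$. Put $\Lambda:=L+pA$. The ideal of $\Gamma$, twisted by $\Lambda$, is globally generated. Hence
\begin{equation}\label{nef}
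\Lambda-\Delta\ \text{ is nef on }\widetilde Z.
\end{equation}

For $0\le i\le r-1$ put $\Theta_i:=(\Lambda-\Delta)^i\Lambda^{r-1-i}$, a product of nef classes. On $\widetilde Z$ we have
\begin{equation}\label{chain}
0\le\Delta\,\Theta_i\le C\,B\,\Theta_i\le C\,A\,\Theta_i\le C\,A\,\Lambda^{r-1}.
\end{equation}
The second inequality follows from \eqref{effective}, and the third holds because $A-B$ is nef. The last one follows by iterating
\[
A\,\Theta_{i-1}-A\,\Theta_i=\Delta\,A\,(\Lambda-\Delta)^{i-1}\Lambda^{r-1-i}\ge0.
\]
Since $A$ comes from $\ol Y$, we have $A^{m+1}=0$. Therefore
\begin{equation}\label{small}
\int_{\widetilde Z}A\,\Lambda^{r-1}=\int_ZA\,(L+pA)^{r-1}=O(p^{m-1}).
\end{equation}

It remains to account for the Chern classes in \eqref{segre}. They are fixed polynomials in the $\xi_j$, as $T_\pi$ is filtered by the line bundles attached to roots of $G$. Fix a rational $\varepsilon>0$ such that all $L\pm\varepsilon\xi_j$ are ample. Express the $\xi_j$ through $L$ and the $L+\varepsilon\xi_j$, and write $-\Delta=(\Lambda-\Delta)-\Lambda$. Then \eqref{segre} becomes a linear combination, with coefficients independent of $p$, of numbers
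\[
\Delta\,(\Lambda-\Delta)^i\,M_1\cdots M_{r-1-i},\qquad M_\alpha\in\{\Lambda,\ L,\ L+\varepsilon\xi_1,\dots,L+\varepsilon\xi_g\}.
\]
Both $M_\alpha$ and $2\Lambda-M_\alpha$ are nef, so each such number lies between $0$ and $2^r\Delta\,\Theta_i$. By \eqref{chain} and \eqref{small}, $\Gamma\cdot Z=O(p^{m-1})$, as required.
\end{prf}

\noindent{\bf Problem D: proof of Theorem \ref{general}.}
Take $p$ so large that Lemma \ref{upper} holds for all $\nu$, and Lemma \ref{meet} for all $\mu$ with $c(\mu)=n$.

Let $c(\tau)=n$, and let $\mu$ be given by Lemma \ref{zips} c). The point supplied by Lemma \ref{meet} lies over a point of $X$ whose Jacobian belongs to $\ol S_\tau$. Since $X$ maps to $V_p$, this proves b).

Now let $c(\nu)<n$. Given a non-zero sequence, lower by one the first entry at which its maximum is attained. The result is again a type, and its codimension is larger by one. Since $n\le3g-3\le N+g$, repeating this operation leads from $\nu$ to a type $\tau\le\nu$ with $c(\tau)=n$. By Oort's theorem $\ol S_\tau\subset\ol S_\nu$, so the preimage of $\ol S_\nu$ in $X$ is non-empty.

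As $\A_g$ is smooth, every component of this preimage has dimension at least $n-c(\nu)$. The strata in $\ol S_\nu\setminus S_\nu$ have codimension greater than $c(\nu)$. By Lemma \ref{upper}, their preimages have dimension at most $n-c(\nu)-1$. So the general point of each component has type exactly $\nu$. Using Lemma \ref{upper} once more, we find that the locus of type $\nu$ in $X$ is non-empty of pure dimension $n-c(\nu)$. Since $X\to V_p$ is \'etale, a) follows. \hfill$\Box$

\medskip

\noindent{\bf Problem A: proof of Theorem \ref{main}.}
The monodromy group of $\M_g$ is $\Sp_{2g}(\mathbb Z)$. So Theorem \ref{general} applies to $V=\M_g\otimes\Qb$, with $n=3g-3$. \hfill$\Box$

\medskip

\noindent{\bf Problem B.}
Let $f\ge0$ and $1\le a\le g-f$. Define $\nu_i:=i$ for $i\le f$ and $\nu_i:=\min(i-1,g-a)$ for $i>f$. This type has $p$-rank $f$, $a$-number $a$ and codimension $g-f+a(a-1)/2$. Theorem \ref{main} gives the following.

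\begin{cor}
Let $p\ge p_0(g)$, $f\ge0$ and $1\le a\le g-f$. If
\[
\frac{a(a-1)}2<2g-3+f,
\]
there is a smooth curve of genus $g$ over $\Fb$ with $p$-rank $f$ and $a$-number $a$.
\end{cor}

\noindent{\bf Problem C.}
The hyperelliptic locus has dimension $2g-1$, and its monodromy group has finite index in $\Sp_{2g}(\mathbb Z)$ by a theorem of A'Campo \cite{AC}. So Theorem \ref{general} applies to it.

\begin{cor}
Fix $g\ge2$. For large $p$, every type $\nu$ with $c(\nu)<2g-1$ occurs for a smooth hyperelliptic curve of genus $g$ over $\Fb$. The locus of such curves has a component of dimension $2g-1-c(\nu)$.
\end{cor}

\section{Conclusion}\label{conclusion}

A dense open substack of a Hodge generic $V$ is again Hodge generic. So for large $p$ the curves found above can be chosen outside the reduction of any given proper closed subset of $V$. In Theorem \ref{main} with $g\ge3$, for example, they can be chosen without non-trivial automorphisms.

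The same remark applies to part b). The types $(0,0,0,1,2)$ and $(0,0,0,1,2,3)$ have codimension $3g-3$ for $g=5$ and $g=6$, and their strata lie in the supersingular locus \cite{Oort}. The existence of supersingular curves of these genera is a recent theorem of Ray (see the introduction of \cite{five}). Theorem \ref{general} shows that for large $p$ such curves can be found in these closed strata and in the reduction of any given dense open substack of $\M_g$.

Two points remain open. We have no explicit bound for $p_0(g)$. Also, when $c(\nu)=3g-3$ we obtain a smooth curve only in the closure of $S_\nu$. The argument does not exclude that every such curve has a more special type.

\appendix

\section{Proof of Lemma \ref{lift}}\label{app}

\begin{prfn}{Lemma \ref{lift}}
We may assume that $\rho<\infty$. Pass to a standard affine chart $\mathbb A^l$ containing the centre of $a$, so that $a\in\oo^l$. Put $e:=\dim\Xi$. For a vector, let $v$ denote the least valuation of its coordinates.

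A general linear map $\lambda:\mathbb A^l\to\mathbb A^e$ over $k$ is finite and surjective on $\Xi$, of degree at most $\kappa$. Let $a_1,\dots,a_s$ be the $K$-points of $\Xi$ above $\lambda(a)$. By finiteness they lie in $\oo^l$. The residue field of $\oo$ is the infinite field $k$, so there is a linear form $w$ over $k$ with
\[
v\bigl(w(a-a_i)\bigr)=v(a-a_i),\qquad i=1,\dots,s.
\]

The image of $\Xi$ under $(\lambda,w)$ is a closed hypersurface in $\mathbb A^{e+1}$, finite over $\mathbb A^e$. Its reduced equation $R$ may be taken monic in the last variable, of degree at most $\kappa$ in that variable. Since $\Xi$ is reduced, $R(\lambda,w)$ belongs to its ideal, so
\[
v\bigl(R(\lambda(a),w(a))\bigr)\ge\rho.
\]
Every root of $R(\lambda(a),\,\cdot\,)$ is one of the $w(a_i)$. Hence $R(\lambda(a),w(a))$ is a product of at most $\kappa$ factors $w(a-a_i)$. One of them has valuation at least $\rho/\kappa$, and the corresponding $a_i$ is the required arc.
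\end{prfn}

\end{document}
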